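\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}[maintheorem]
\numberwithin{equation}{section}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Optimal transcendence measures]{Optimal transcendence measures via a transfer to function fields}
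\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Transcendence measures derived from Roth's theorem or from the Subspace Theorem, beginning with Baker's in 1964, show that certain numbers are $S$- or $T$-numbers without deciding which. We decide this for numbers whose digits, in an arbitrary algebraic base, have linear complexity and contain overlaps at every scale. Such a number lies in the base field, or is a Liouville number over that field, or is an $S$-number. In particular, every linearly recurrent Arnoux--Rauzy word gives an $S$-number in every algebraic base and at every place. We also show that a real number of linear complexity satisfying Baker's hypothesis is never a $T$-number. No functional equation is needed. The proof moves an exceptionally good algebraic approximation to a function field, where it contradicts an inequality of Roth type that is uniform in the degree.
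\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field, $\vv$ a place of $K$, and $\beta\in K$ with $|\beta|_\vv>1$. An infinite word $\mathbf a=a_0a_1\cdots$ over a finite subset of $K$ defines the number
\[
\xi=\sum_{i\geq0}a_i\beta^{-i}\in K_\vv .
\]
When $\mathbf a$ is combinatorially simple, one can often prove that $\xi$ is transcendental, and the next problem is to locate it in Mahler's classification. Recall that the exponent $\omega_d(\xi)$ measures how small integer polynomials of degree at most $d$ can be at $\xi$. A transcendental number is an \emph{$S$-number} if $\omega_d(\xi)=O(d)$, a \emph{$U$-number} if some $\omega_d(\xi)$ is infinite, and a \emph{$T$-number} otherwise; see~\cite[Chapters~3 and~9]{Bu}. By the box principle, linear growth is the slowest possible.

Baker~\cite{Ba} showed that a real number with a sufficiently dense sequence of rational approximations violating Roth's inequality is a Liouville number, an $S$-number or a $T$-number. Adamczewski and Cassaigne~\cite{AC} brought such ideas to automatic numbers. Adamczewski and Bugeaud~\cite{AB07,AB11} then obtained the same three possibilities for all irrational numbers of linear complexity in an integer base. Recently, Nguyen~\cite{Ng} treated arbitrary algebraic bases by means of the refined Diophantine exponent. For Sturmian words with bounded partial quotients and for $k$-bonacci words, he proved that $\xi$ is an $S$- or a $T$-number when $\beta$ is a Pisot number of degree at most $2$ and the digits lie in $\{0,\ldots,\lfloor\beta\rfloor\}$.

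These measures rest on counting the solutions of a Diophantine inequality. The count grows with the degree, and the resulting bound for $\omega_d(\xi)$ in~\cite{Ng} is $(2d)^{c(\log4d)(\log\log4d)}$. Linear bounds are available for some numbers attached to a functional equation~\cite{Ga}, and are conjectured for all transcendental values of Mahler functions~\cite[Conjecture~5.1]{AF26}. Here we obtain linear bounds from combinatorial hypotheses alone.

Let $p(n)$ be the number of factors of $\mathbf a$ of length $n$. We say that $\mathbf a$ has \emph{linear complexity} if it is not eventually periodic and $p(n)=O(n)$.

\begin{definition}
An \emph{overlap} is a factor $a_r\cdots a_{t-1}$ with a period $q$ such that $t-r>2q$. Its \emph{excess} is $t-r-2q$. The word $\mathbf a$ has \emph{dense overlaps} if there is $c>0$ such that, for every large $N$, its prefix of length $N$ contains an overlap of excess at least $cN$.
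\end{definition}

All aperiodic episturmian words, and in particular all Sturmian and Arnoux--Rauzy words, have linear complexity and dense overlaps. So do all codings of an irrational rotation by two arcs; see Section~\ref{sec:words}.

We normalize absolute values so that the product formula holds and the absolute Weil height is $\mathrm H(x)=\prod_\ww\max\{1,|x|_\ww\}$, and we put $\mathrm h=\log\mathrm H$. Algebraic numbers are taken in an algebraic closure of $K_\vv$.

\begin{maintheorem}\label{A}
Assume that $\mathbf a$ has linear complexity and dense overlaps. There is a constant $C$ such that, for every $d\geq1$,
\[
|\xi-\alpha|_\vv\geq\mathrm H(\alpha)^{-Cd^2}
\]
for all but finitely many algebraic numbers $\alpha\notin K$ of degree at most $d$.
\end{maintheorem}

There is no restriction on $\beta$. A number of degree $d$ has naive height comparable to $\mathrm H(\alpha)^d$, so the exponent is linear in $d$ in the classical normalization. Call $\xi$ a \emph{$K$-Liouville number} if, for every $\omega$, there are infinitely many $\alpha\in K$ with $0<|\xi-\alpha|_\vv<\mathrm H(\alpha)^{-\omega}$. Such a number is a $U$-number.

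\begin{maincorollary}\label{A1}
In the situation of Theorem~\ref{A}, the number $\xi$ belongs to $K$, or is a $K$-Liouville number, or is an $S$-number. It is never a $T$-number.
\end{maincorollary}

A real number of linear complexity in an integer base is a Liouville number exactly when the Diophantine exponent of its expansion is infinite~\cite{AB11}. For expansions with dense overlaps, the Mahler class can thus be read off from the digits.

In integer bases, the overlaps can be replaced by Baker's hypothesis.

\begin{maintheorem}\label{B}
Let $\xi$ be a real number whose expansion in some integer base has linear complexity. Assume that there are $\epsilon>0$ and fractions $p_i/q_i$, with $2\leq q_1<q_2<\cdots$, such that
\[
\left|\xi-\frac{p_i}{q_i}\right|<q_i^{-2-\epsilon}\quad\text{and}\quad\limsup_{i\to\infty}\frac{\log q_{i+1}}{\log q_i}<\infty .
\]
Then $\xi$ is either a Liouville number or an $S$-number.
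\end{maintheorem}

A word is \emph{linearly recurrent} if, for some integer $L$ and all $\ell$, each factor of length $\ell$ occurs in each factor of length $L\ell$. For these words the Liouville case disappears.

\begin{maintheorem}\label{C}
If $\mathbf a$ is linearly recurrent and has dense overlaps, then $\xi$ belongs to $K$ or is an $S$-number. If $\mathbf a$ is a linearly recurrent Arnoux--Rauzy word, then $\xi$ is an $S$-number.
\end{maintheorem}

The second assertion covers the $k$-bonacci words and the Sturmian words with bounded partial quotients~\cite{Du}. Compared with~\cite[Theorem~D]{Ng}, it excludes $T$-numbers and removes all the conditions on the base, the place and the values of the digits.

The proofs have two parts. First, we show that the low complexity of $\mathbf a$ forces a very good approximation $\alpha$ to come from an algebraic function, and that the approximation persists over a function field. The Subspace Theorem is used here only in its qualitative form, and at a scale so small that its dependence on $d$ is harmless. Second, we apply an inequality of Roth type over that function field.

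To state it, let $B$ be a compact connected Riemann surface. For $p\in B$, extend $\ord_p$ to an algebraic closure of $\mathbb C(B)$ and define the \emph{contact}
\[
\delta_p(y,\alpha)=\ord_p(y-\alpha)+\delta_p(y,\infty)+\delta_p(\alpha,\infty),\qquad
\delta_p(y,\infty)=\max\{0,-\ord_py\}.
\]
It is non-negative and satisfies $\delta_p(x,z)\geq\min\{\delta_p(x,y),\delta_p(y,z)\}$. The height of $A=\sum A_iY^i\in\mathbb C(B)[Y]$ is $\mathfrak h(A)=-\sum_p\min_i\ord_pA_i$. Let $m_p(y)$ be the maximum of $\delta_p(y,\alpha)$ as $\alpha$ runs over $\infty$ and the roots of $A$.

\begin{maintheorem}\label{D}
There is an absolute constant $c_0>0$ with the following property. Let $B$ have genus $g$, let $A\in\mathbb C(B)[Y]$ be squarefree of degree $e\geq1$, and let $y\in\mathbb C(B)$ with $A(y)\neq0$. For every finite set $\Sigma\subset B$,
\[
\sum_{p\in\Sigma}m_p(y)\leq2\deg y+c_0\bigl(e\,\mathfrak h(A)+g+|\Sigma|+1\bigr).
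\]
\end{maintheorem}

Inequalities of this kind, with $2+\epsilon$ in place of $2$ and an error term depending on $\epsilon$ and $A$, are well known; see Osgood~\cite{Os} and Yamanoi~\cite{Ya04}. What we need is the linearity of the error in $e\,\mathfrak h(A)$. Knowing no published reference for it, we give a complete proof.

\begin{remark}
We expect that no number of linear complexity is a $T$-number, but we do not prove this. Our argument needs approximations that beat Roth's exponent, possibly with the help of a second place as in Ridout's theorem. It says nothing, for instance, about the Thue--Morse number. Also, we obtain no effective bound for the exceptions in Theorem~\ref{A}.
\end{remark}

Section~\ref{sec:words} contains the combinatorics. Theorem~\ref{D} is proved in Section~\ref{sec:roth}, and the transfer to function fields is set up in Section~\ref{sec:transfer}. Section~\ref{sec:measures} proves Theorems~\ref{A} and~\ref{B} and Corollary~\ref{A1}, and Section~\ref{sec:LR} proves Theorem~\ref{C}.

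\section{Words of linear complexity}\label{sec:words}

\subsection{A decomposition of the partial sums}
We write $\xi_x=\sum_{i<x}a_i\beta^{-i}$. The complexity hypothesis is used only through the next lemma, which comes from the standard analysis of Rauzy graphs.

\begin{lemma}\label{decomp}
Assume that $\mathbf a$ has linear complexity. There is a constant $k_0$ such that, for all integers $n\geq1$ and $0\leq x\leq x'$,
\[
\xi_{x'}-\xi_x=\sum_{l=1}^{L}\beta^{-u_l}\pi_l,\qquad L\leq k_0\Bigl(1+\frac{x'-x}{n}\Bigr),
\]
where the $u_l$ are integers in $[x,x']$, the $\pi_l\in K$ take at most $k_0$ distinct values, and $\mathrm h(\pi_l)\leq k_0n$.
\end{lemma}

\begin{proof}
Suppose that $p(n)\leq\kappa n$ for all $n\geq1$. Choose $m\in[n,2n)$ with $p(m+1)-p(m)\leq2\kappa$. At most $2\kappa$ factors of length $m$ have more than one extension to the right. Call them \emph{special}, and call a position where one of them starts a \emph{cut}. Any $p(m)+1$ consecutive positions contain a cut, since otherwise $\mathbf a$ would be eventually periodic. The \emph{piece} of $\mathbf a$ between two consecutive cuts is determined by the special factor at the first cut and the letter following that factor. Hence there are $O(1)$ different pieces, all of length $O(n)$.

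Call a cut $u$ \emph{periodic} if the least period of its special factor is at most $n/4$. Let $R_u$ then be the value at $1/\beta$ of the generating series of the periodic word that extends this factor. There are $O(1)$ values $R_u$, of logarithmic height $O(n)$. Call a piece \emph{plain} if its ends $u<u'$ are periodic cuts with $u'-u\leq n/2$. By the theorem of Fine and Wilf, the two periodic extensions agree from $u'$ on, so that
\[
\xi_{u'}-\xi_u=\beta^{-u}R_u-\beta^{-u'}R_{u'}.
\]
A run of consecutive plain pieces therefore contributes only two terms.

Two non-periodic cuts with the same special factor are more than $n/4$ apart. So only $O(1+(x'-x)/n)$ pieces in $[x,x']$ are not plain. Each of them contributes one term, as do the incomplete pieces at the two ends.
\end{proof}

\subsection{Families of words with dense overlaps}

\begin{proposition}\label{epi}
Every aperiodic episturmian word has linear complexity and dense overlaps.
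\end{proposition}

\begin{proof}
We use standard facts from~\cite{GJ,JV}. On $k$ letters, $p(n)\leq(k-1)n+1$. The word has the same factors as the limit of the palindromes $u_j$, where $u_0$ is empty and $u_{j+1}$ is the shortest palindrome beginning with $u_jx_j$, for some sequence of letters $(x_j)$. We have $|u_{j+1}|+1\leq2(|u_j|+1)$. The return words to $u_j$ have length at most $|u_j|+1$, so $u_j$ occurs in every factor of length $2|u_j|$. Finally, if $i<j$ is maximal with $x_i=x_j$, then $u_{j+1}=u_ju_i^{-1}u_j$. This word has period $|u_j|-|u_i|$ and excess $|u_i|$.

Given a large $N$, let $l$ be maximal with $2|u_l|\leq N$. Two of the letters $x_{l-k-1},\ldots,x_{l-1}$ coincide. Hence the prefix of length $N$ contains an overlap of excess at least $|u_{l-k-1}|\geq2^{-k-3}N-1$.
\end{proof}

\begin{proposition}
The coding of an orbit of an irrational rotation by two complementary non-empty half-open arcs has linear complexity and dense overlaps.
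\end{proposition}

\begin{proof}
The word is not eventually periodic, and $p(n)\leq2n$. Let $\theta$ be the angle. Call a convergent $p_j/q_j$ of $\theta$ \emph{good} if $q_j|q_j\theta-p_j|<1/\sqrt5$. By Borel's theorem, one of any three consecutive convergents is good. If $p_j/q_j$ is not good, then $q_{j+1}\leq\sqrt5q_j$. So the last good convergent $p/q$ with $q\leq N/1000$ satisfies $\delta=|q\theta-p|<5000/N$.

If $a_i\neq a_{i+q}$, then for some integer $m$ the number $i\theta-m$ lies in one of two fixed half-open intervals of length $\delta$. For each interval, the integers $ip-mq=q(i\theta-m)-i(q\theta-p)$ arising from different $i<N$ are distinct, and they lie in a range of length $N\delta+1$. So there are at most $2N\delta+4$ such $i$. Hence $a_i=a_{i+q}$ for $L$ consecutive indices $i<N-q$, where
\[
L+1\geq\frac{N-q}{2N\delta+5}\geq\max\Bigl\{\frac{11q}{10},\frac{N}{20000}\Bigr\}.
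\]
This gives an overlap of excess $L-q\gg N$.
\end{proof}

\section{A uniform Roth inequality over function fields}\label{sec:roth}

For constant targets, Theorem~\ref{D} follows by counting the zeros of $y'$. For moving targets we replace $y'$ by $y'-v$, where $v$ interpolates their velocities. We take for $v$ the horizontal lift defined by the hyperbolic metrics of the fibres, a standard tool in moduli theory (see~\cite{Sc}), and we estimate it by means of holomorphic motions. These were brought to bear on moving targets by Yamanoi~\cite{Ya13}. In this section, implied constants are absolute unless stated otherwise.

\subsection{Analytic prerequisites}
Consider finitely many holomorphic maps from the unit disc $\mathbb D$ to the Riemann sphere, with disjoint graphs and including the constants $0,1,\infty$. Call them \emph{targets}. Let $\Omega_\tau$ be the complement of their values at $\tau$, and let $e^{\varphi(\tau,z)}|dz|^2$ be its hyperbolic metric, so that $\varphi_{z\bar z}=e^\varphi/2$.

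\begin{lemma}\label{chart}
The function $\varphi$ is smooth. For each $z_0\in\Omega_0$ there is a holomorphic function $\Pi(\tau,\zeta)\in\Omega_\tau$, defined on a bidisc of absolute radius, such that $\Pi(0,0)=z_0$, $\Pi_\zeta\neq0$, and
\[
\tilde\varphi(\tau,\zeta)=\varphi(\tau,\Pi(\tau,\zeta))+\log|\Pi_\zeta(\tau,\zeta)|^2
\]
and its derivatives of order at most $3$ are $O(1)$ at the origin.
\end{lemma}

\begin{proof}
By~\cite{BR,Sl}, the motion of the targets extends to quasiconformal homeomorphisms $h_\tau$ of the sphere, with $h_0=\mathrm{id}$. Both $h_\tau(z)$ and the Beltrami coefficient of $h_\tau$ are holomorphic in $\tau$, and the latter has norm at most $|\tau|$. Let $\pi:\mathbb D\to\Omega_0$ be a universal covering with $\pi(0)=z_0$, and let $\mu_\tau$ be the Beltrami coefficient of $h_\tau\circ\pi$.

Let $f_{\tau,\tau'}$ be the quasiconformal map fixing $0,1,\infty$ whose coefficient is $\mu_\tau$ in $\mathbb D$ and, outside $\mathbb D$, the reflection of $\mu_{\overline{\tau'}}$ in the unit circle. It depends holomorphically on $(\tau,\tau')$ by the theorem of Ahlfors and Bers~\cite{AhB}, and $f_{\tau,\bar\tau}(\mathbb D)=\mathbb D$ by symmetry. Put
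\[
\Pi(\tau,\cdot)=h_\tau\circ\pi\circ f_{\tau,0}^{-1},\qquad F(\tau,\tau',\cdot)=f_{\tau,\tau'}\circ f_{\tau,0}^{-1}
\]
on $f_{\tau,0}(\mathbb D)$. These maps are continuous, and holomorphic in $\zeta$. Their Taylor coefficients at a point $f_{\tau,0}(x)$ are limits of divided differences at points $f_{\tau,0}(x_i)$, which are holomorphic in the parameters. So both maps are holomorphic in all variables.

Normalized quasiconformal maps of bounded dilatation form a compact family. Hence $\Pi$ and $F$ are defined, and $F=O(1)$, on a polydisc of absolute radius. Now $\Pi(\tau,\cdot)$ is a covering of $\Omega_\tau$, and $F(\tau,\bar\tau,\cdot)$ is a conformal map onto $\mathbb D$. Therefore
\[
\tilde\varphi=\log\frac{4|F_\zeta|^2}{(1-|F|^2)^2}\bigg|_{\tau'=\bar\tau}.
\]
Since $F(0,0,\zeta)=\zeta$, Cauchy's estimates give the bounds. The formula also shows that $\varphi$ is smooth near $(0,z_0)$, hence everywhere by a change of base point.
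\end{proof}

Now let the targets be defined locally on a Riemann surface $B^\circ$ with hyperbolic metric $\rho|dt|$, where $t$ is a local coordinate. Put
\[
v=-\varphi_{t\bar z}/\varphi_{z\bar z},\qquad\varkappa=\varphi_{t\bar t}-|v|^2\varphi_{z\bar z}.
\]

\begin{lemma}\label{velocity}
We have
\begin{equation}\label{v1}
|v_{\bar z}|\ll\rho,\qquad|v_{\bar t}+\bar vv_{\bar z}|\ll\rho^2e^{-\varphi/2},\qquad|\varkappa|\ll\rho^2 .
\end{equation}
If $\alpha$ is a target, $|z|,|\alpha(t)|\leq R$ and $\delta=|z-\alpha(t)|$, then
\begin{equation}\label{v2}
|v-\alpha'|+\rho e^{-\varphi/2}\ll_R\rho\,\delta(1+|\log\delta|).
\end{equation}
\end{lemma}

\begin{proof}
The statements do not depend on the coordinate $t$. So we may take for $t$ the coordinate $\tau$ of the universal covering and work at $\tau=0$, where $\rho=2$.

The form $i\partial\bar\partial\varphi$ equals $i\partial\bar\partial\tilde\varphi$ in the chart of Lemma~\ref{chart}. The field $V=\partial_t+v\partial_z$ is the lift of $\partial_t$ orthogonal to the fibres for this form, and $\varkappa$ is its square norm. The other two quantities in~\eqref{v1} are the components of $\bar\partial V$ along $\partial_{\bar z}$ and $\overline V$. So~\eqref{v1} can be checked in the chart, where it follows from Lemma~\ref{chart}.

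At the origin of the chart, $v=\Pi_\tau+O(|\Pi_\zeta|)$ and $e^{-\varphi/2}\ll|\Pi_\zeta|$. Each of $\Pi$ and $\alpha$ omits $0,1,\infty$ or is constant. By Schottky's theorem, both are bounded by some $C_R$ on a smaller bidisc. Thus $\log(3C_R/|\Pi-\alpha|)$ is positive and pluriharmonic, and by Harnack's inequality its gradient at the origin is at most a constant times its value. This bounds $|\Pi_\tau-\alpha'|+|\Pi_\zeta|$ and proves~\eqref{v2}.
\end{proof}

\subsection{Proof of Theorem~\ref{D}}
After an affine substitution with constant coefficients, we may assume that $0$ and $1$ differ from $y$ and from the roots of $A$. Take as targets these roots and $0,1,\infty$. Let $m_p$ now be the largest contact of $y$ with a target; this can only increase it. If $\alpha_1,\ldots,\alpha_e$ are the roots, Gauss's lemma and the product formula give
\begin{equation}\label{disc}
\sum_p\sum_{i<j}\delta_p(\alpha_i,\alpha_j)=(e-1)\mathfrak h(A).
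\end{equation}
So there is a set $S\supseteq\Sigma$, with $3\leq|S|\leq|\Sigma|+(2e+1)\mathfrak h(A)+3$, such that the targets are locally holomorphic and disjoint on $B^\circ=B\setminus S$. The hyperbolic area of $B^\circ$ is $2\pi(2g-2+|S|)$. Let $S'$ be the union of $S$ and the finite set where $m_p>0$.

\emph{A differential inequality.} On $B\setminus S'$, put
\[
\sigma=y'-v(t,y),\qquad\psi=\tfrac12\varphi(t,y)-\log\rho,\qquad\Psi=\log\bigl(|\sigma|^2+e^{-2\psi}\bigr).
\]
Then $e^\Psi|dt|^2$ is a smooth conformal metric on $B\setminus S'$. Write $\langle f_1,f_2\rangle=e^{2\psi}f_1\bar f_2$, with norm $\|\cdot\|$, and set $\nabla\sigma=\sigma_t+2\psi_t\sigma$ and $J=1+\|\sigma\|^2$. The chain rule gives
\[
\sigma_{\bar t}=-(v_{\bar t}+\bar vv_{\bar z})-v_{\bar z}\bar\sigma,\qquad
\partial_t\partial_{\bar t}\,\varphi(t,y(t))=\varkappa+\varphi_{z\bar z}|\sigma|^2 .
\]
By~\eqref{v1}, it follows that
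\begin{equation}\label{bounds}
\|\sigma_{\bar t}\|^2\ll\rho^2J,\qquad|\psi_{t\bar t}|\ll\rho^2J .
\end{equation}
Let $a=\langle\nabla\sigma,\sigma\rangle$ and $b=\langle\sigma,\sigma_{\bar t}\rangle$, so that $J_t=a+b$. With $G=\|\nabla\sigma\|^2-\|\sigma_{\bar t}\|^2$, direct computation gives
\[
\operatorname{Re}(a-b)_{\bar t}=G+2\psi_{t\bar t}\|\sigma\|^2,\qquad
\operatorname{Re}\bigl((a-b)J_{\bar t}\bigr)=|a|^2-|b|^2=G\|\sigma\|^2 .
\]
Put $X=b/J$. Then $X\,dt$ is a global $1$-form on $B\setminus S'$, and $|X|\ll\rho$. Since $\Psi_t=2X+(a-b)/J-2\psi_t$, we obtain from~\eqref{bounds}
\begin{equation}\label{curv}
\Psi_{t\bar t}=2\operatorname{Re}X_{\bar t}+\frac{G}{J^2}-\frac{2\psi_{t\bar t}}{J}\geq2\operatorname{Re}X_{\bar t}-O(\rho^2).
\end{equation}

\emph{Behaviour at the punctures.} Let $t$ be centred at $p\in S'$, and put $\mu_p=m_p-1-2\delta_p(y,\infty)$. We claim that, as $t\to0$,
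\begin{equation}\label{cusp}
\Psi\leq2\mu_p\log|t|+o(\log(1/|t|)).
\end{equation}
Constants may depend on all the data here. We have $\rho=O(1/(|t|\log(1/|t|)))$. Suppose that $y(p)\neq\infty$. Choose a target $\alpha$ with contact $m_p$, taking $\alpha=0$ if $m_p=0$. It is a convergent Puiseux series, with $y-\alpha=O(|t|^{m_p})$ and $y'-\alpha'=O(|t|^{m_p-1})$. So~\eqref{v2} gives~\eqref{cusp}. If $y(p)=\infty$, we apply this after the substitution $z\mapsto1/z$, which divides $e^\Psi$ by $|y|^4$.

\emph{Integration.} Fix a large $x_0$ and let $R>x_0$. Near each $p\in S'$, write $x=\log(1/|t|)$. Let $\chi$ be the continuous function on $B$ that vanishes for $x\geq R$, is affine in $x$ for $x_0\leq x\leq R$, and equals $1$ elsewhere. Integrate~\eqref{curv} against $\chi$. The term with $X$ is bounded by a constant times $(R-x_0)^{-1}\int_{x_0}^Rdx/x$, which tends to $0$. Hence
\[
\liminf_{R\to\infty}\int\chi\,\Delta\Psi\geq-O(g+|S|).
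\]
Let $e^{\Psi_0}|dt|^2$ be a smooth metric on $B$, so that $\int\Delta\Psi_0=4\pi(2g-2)$. Let $f_p(x)$ be the mean of $\Psi-\Psi_0$ on the circle $|t|=e^{-x}$ around $p$. Green's formula and~\eqref{cusp} give
\[
\int\chi\,\Delta(\Psi-\Psi_0)=2\pi\sum_{p\in S'}\frac{f_p(R)-f_p(x_0)}{R-x_0}\leq-4\pi\sum_{p\in S'}\mu_p+o(1).
\]
Thus $\sum_{p\in S'}\mu_p\leq O(g+|S|)$. All the poles of $y$ lie in $S'$, and $m_p\geq1$ on $S'\setminus S$. Therefore
\[
\sum_{p\in\Sigma}m_p\leq|S|+\sum_{p\in S'}(m_p-1)\leq2\deg y+O(g+|S|),
\]
which proves the theorem.\qed

\section{Transfer to function fields}\label{sec:transfer}

\subsection{Diophantine prerequisites}
If $x\neq0$ has degree at most $d$ over $K$, Liouville's inequality states that $|x|_\vv\geq\mathrm H(x)^{-d}$. We also use the Subspace Theorem~\cite[Theorem~7.2.2]{BG}. For $\mathbf x\in K^l$, let $|\mathbf x|_\ww$ be the maximum norm and $\mathrm H(\mathbf x)=\prod_\ww|\mathbf x|_\ww$.

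\begin{theorem}\label{subspace}
Let $\mathcal S$ be a finite set of places of $K$, and let $\epsilon>0$. For $\ww\in\mathcal S$, let $L_{1,\ww},\ldots,L_{l,\ww}$ be a basis of the linear forms on $K^l$. Finitely many hyperplanes contain all the non-zero $\mathbf x\in K^l$ with
\[
\prod_{\ww\in\mathcal S}\prod_{i=1}^l\frac{|L_{i,\ww}(\mathbf x)|_\ww}{|\mathbf x|_\ww}\leq\mathrm H(\mathbf x)^{-l-\epsilon}.
\]
\end{theorem}

\subsection{The limit field}\label{setting}
We shall argue with sequences of counterexamples. It is convenient to regard them as elements of an ultrapower with a normalized height, as in the theory of globally valued fields~\cite{BH}.

Fix a non-principal ultrafilter on $\mathbb N$. All limits are taken along it, and sequences that agree almost everywhere are identified. Fix a sequence $n=(n_j)$ of positive integers tending to infinity. For a sequence $x=(x_j)$, put
\[
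\nu(x)=\lim\frac{-\log|x_j|_\vv}{n_j\log|\beta|_\vv},\qquad\hgt(x)=\lim\frac{\mathrm h(x_j)}{n_j\log|\beta|_\vv},
\]
the latter when the $x_j$ are algebraic. The sequences in $K$ with $\hgt(x)<\infty$ form a field $\cK$. We say that $x$ has \emph{degree at most $d$} if $[K(x_j):K]\leq d$ for almost all $j$. In that case,
\begin{equation}\label{liouville}
x\neq0\quad\Longrightarrow\quad\nu(x)\leq d\hgt(x).
\end{equation}

Suppose we are given finitely many sequences of integers of size $O(n_j)$, called \emph{exponents}. Together with $n$ and $1$ they generate a totally ordered group. Its quotient by $\mathbb Z$ is torsion-free, so the group splits as $\mathbb Z\oplus\Gamma$. For $\gamma\in\Gamma$, put
\[
z^\gamma=(\beta^{-\gamma_j})\in\cK,\qquad\deg\gamma=\lim\gamma_j/n_j=\nu(z^\gamma).
\]
The non-zero elements of $\Gamma$ are unbounded. So in a non-trivial $K$-linear combination of the $z^\gamma$, the term with the least exponent dominates at $\vv$. Hence the group algebra $\cR=K[\Gamma]$ embeds in $\cK$. For $G\in\cR$, let $\ord G$ be the least degree of an exponent of $G$. Let $\cR_s$ be the $K$-span of the $z^\gamma$ with $0\leq\deg\gamma\leq s$.

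Fix $\gamma_0\in\Gamma$ of degree $1$. For a finite set $\Phi\subset\Gamma/\mathbb Z\gamma_0$ and an integer $D\geq1$, let $\Lambda(\Phi,D)$ be the set of $\gamma\in\Gamma$ lying above $\Phi$ with $0\leq\deg\gamma<D$. It has exactly $D|\Phi|$ elements. Given $\epsilon>0$ and a finite set $\Xi\subset\Gamma$, a large box $\Phi$ satisfies $|\Phi+\Xi|\leq(1+\epsilon)|\Phi|$.

Finally, let $P=(P_1,\ldots,P_k)\in\cK^k$. Denote by $\cM_{E,s}$ the set of values at $P$ of polynomials of degree at most $E$ with coefficients in $\cR_s$.

From now on, \emph{$O(1)$ stands for a quantity bounded in terms of $\beta$, $\vv$, upper bounds for $k$ and the $\hgt(P_i)$, and the parameters called $c,d,e,E,\epsilon$}. It never depends on $\Gamma$, nor on the parameters called $s,D,T,M$. The whole argument rests on this uniformity.

Put $\vartheta=\mathrm h(\beta)/\log|\beta|_\vv\geq1$. Elements of $\cM_{E,s}$ satisfy $\nu\geq-O(1)$. Let $Q\neq0$ be a polynomial of degree at most $e$ with coefficients in $\cM_{E,s}$. Estimating place by place, we get
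\begin{equation}\label{heights}
\hgt(Q(\alpha))\leq\vartheta s+e\hgt(\alpha)+O(1),\qquad\hgt(\eta)\leq\vartheta s+O(1)\ \text{ if }Q(\eta)=0 .
\end{equation}

\subsection{Small values are small for a formal reason}
The next lemma is in the spirit of Corvaja and Zannier~\cite{CZ}. The use of an almost invariant set of multipliers goes back to Steinmetz~\cite{St}.

\begin{lemma}\label{short}
Let $x_1,\ldots,x_R\in\cK$ satisfy $\hgt(x_i)\leq H$, and put $D_0=\lceil4(R+1)^2H\rceil+2$. Suppose that $G_1,\ldots,G_R\in\cR$ are not all zero and that
\[
\nu\Bigl(\sum_iG_ix_i\Bigr)\geq\min_i\ord G_i+D_0 .
\]
Then $\sum_i\lambda_ix_i=0$ for some $\lambda_i\in\cR_{D_0}$, not all zero.
\end{lemma}

\begin{proof}
We may assume that no $x_i$ vanishes. Let $\Xi$ be the set of exponents of the $G_i$. After dividing by a monomial and reordering, the least element of $\Xi$ is $0$ and it occurs in $G_1$. Choose $\Phi$ such that $\Phi'=\Phi+\Xi$ has at most $2|\Phi|$ elements. Consider the vector
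\[
\mathbf x=(z^\gamma x_i)_{\gamma\in\Lambda(\Phi',D_0),\ 1\leq i\leq R}
\]
of dimension $l\leq2RD_0|\Phi|$. Let $\mathcal S$ consist of the archimedean places and the places where $|\beta|_\ww\neq1$.

At $\ww\neq\vv$ we take the coordinate forms $X_{\gamma,i}$. At $\vv$ we replace $X_{\gamma,1}$, for each $\gamma\in\Lambda(\Phi,D_0)$, by the form $L_\gamma$ obtained by expanding $z^\gamma\sum G_ix_i$ and discarding the exponents of degree at least $D_0$. This change is triangular for the order of $\Gamma$, so the forms remain independent.

We have $\nu(L_\gamma(\mathbf x))\geq D_0-H$, whereas $\nu(z^\gamma x_1)\leq\deg\gamma+H$. Moreover,
\[
\prod_{\ww\in\mathcal S}|z^\gamma x_i|_\ww\leq\mathrm H(x_i),\qquad\prod_{\ww\notin\mathcal S}|\mathbf x|_\ww\leq\prod_i\mathrm H(x_i).
\]
Multiply the double product of Theorem~\ref{subspace} by $\mathrm H(\mathbf x)^l$, take the logarithm and divide by $n_j\log|\beta|_\vv$. The limit is at most
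\[
l(R+1)H-\!\!\sum_{\gamma\in\Lambda(\Phi,D_0)}\!\!(D_0-2H-\deg\gamma)
\leq D_0|\Phi|\Bigl(2R(R+1)H+2H-\frac{D_0-1}{2}\Bigr),
\]
which is negative. Since $\log\mathrm H(\mathbf x_j)=O(n_j)$, Theorem~\ref{subspace} applies with some $\epsilon>0$. Almost all the $\mathbf x_j$ therefore lie in one hyperplane, whose equation is the required relation.
\end{proof}

Let $\mathcal V_E\subset\cK$ be the span, over the fraction field of $\cR$, of the monomials in $P$ of degree at most $E$. Choose a basis $x_1,\ldots,x_R$ of $\mathcal V_E$ among these monomials.

\begin{lemma}\label{basis}
There is $\Delta=O(1)$ with the following properties.
\begin{itemize}
\item[(i)] For all $G_i\in\cR$, we have $\min_i\ord G_i\geq\nu(\sum G_ix_i)-\Delta$.
\item[(ii)] There is a non-zero $\lambda\in\cR_\Delta$ such that every monomial $x$ in $P$ of degree at most $E$ satisfies $\lambda x=\sum_i\lambda_{x,i}x_i$ with $\lambda_{x,i}\in\cR_\Delta$.
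\item[(iii)] Every non-zero $F\in\cM_{E,s}$ satisfies $\nu(F)\leq s+2\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) follows from Lemma~\ref{short} and the independence of the $x_i$. For (ii), apply Lemma~\ref{short} to a linear relation between $x,x_1,\ldots,x_R$. In the relation it produces, the coefficient of $x$ is non-zero. Let $\lambda$ be the product of these coefficients over all $x$. For (iii), apply (i) to $\lambda F$, whose coordinates lie in $\cR_{s+\Delta}$.
\end{proof}

\subsection{An equation for the approximation}
We now build an auxiliary polynomial as in Mahler's method. The comparison of the dimensions of the spaces $\mathcal V_E$ is similar to that in~\cite{AF23}.

\begin{lemma}\label{equation}
Let $d,e\geq1$ and $0<\epsilon\leq1$. There are $E,C_1=O(1)$ with the following property. Let $y\in\cM_{1,M}$ with $\nu(y)\geq0$, let $\alpha$ have degree at most $d$, and let $D,T$ be positive integers such that
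\[
(1+\epsilon)T\leq(e+1)D,\qquad\min\{T,\nu(y-\alpha)\}>d(\vartheta D+e\hgt(\alpha))+C_1 .
\]
Then $\alpha$ is a root of a non-zero polynomial of degree at most $e$ with coefficients in $\cM_{E,D}$.
\end{lemma}

\begin{proof}
Since $1\leq\dim\mathcal V_E\leq(E+1)^k$, there is $E=O(1)$ with
$\dim\mathcal V_{E+e}\leq(1+\epsilon/3)\dim\mathcal V_E$. We look for $Q(Y)$ as a $K$-linear combination of the $z^\gamma xY^l$, where $\gamma\in\Lambda(\Phi,D)$, $0\leq l\leq e$, and $x$ runs over the basis of $\mathcal V_E$. These $(e+1)D|\Phi|\dim\mathcal V_E$ polynomials are linearly independent.

By Lemma~\ref{basis}(ii) for $\mathcal V_{E+e}$, we can write $\lambda Q(y)=\sum G_ix_i$ with $G_i\in\cR$ linear in $Q$. The exponents of the $G_i$ have non-negative degree. They lie above $\Phi+\Xi$, for a finite set $\Xi$ independent of $\Phi$. If $\Phi$ is a large box, the conditions $\ord G_i\geq T$ amount to at most
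\[
(1+\epsilon/3)^2\,T|\Phi|\dim\mathcal V_E<(e+1)D|\Phi|\dim\mathcal V_E
\]
linear equations. So some $Q\neq0$ satisfies $\nu(Q(y))\geq T-O(1)$. Then $\nu(Q(\alpha))\geq\min\{T,\nu(y-\alpha)\}-O(1)$, and $Q(\alpha)=0$ by~\eqref{liouville} and~\eqref{heights}.
\end{proof}

\subsection{Specialization to a curve}
We write $X=(X_1,\ldots,X_k)$.

\begin{lemma}\label{point}
Let $f_1,\ldots,f_l\in\mathbb C[w,X]$ have degree at most $L\geq1$ in $w$ and at most $E\geq1$ in $X$, and let $f_0\in\mathbb C[w,X]$ be arbitrary. Suppose that the system $f_1=\cdots=f_l=0$, $f_0\neq0$ has a solution over $\overline{\mathbb C(w)}$. Then it has a solution in a finite extension $\mathbb C(B)$ of $\mathbb C(w)$ such that the genus of $B$ and the degrees of the coordinates are at most $kE^{2k}L$.
\end{lemma}

\begin{proof}
Take a component $Z$ of the solution set, and remove from it the other components. Some projection to $\dim Z$ coordinates is dominant and generically finite on $Z$. Giving these coordinates general complex values, we obtain an isolated solution of an enlarged system. It is also an isolated solution of $k$ general $\mathbb C$-linear combinations of the equations. Its closure in $\mathbb P^1\times\mathbb P^k$ is therefore a one-dimensional component of an intersection of $k$ divisors of bidegree $(L,E)$. By B\'ezout's inequality, its two degrees are at most $E^k$ and $kE^{k-1}L$.

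Let $B$ be its normalization. The function $w$ and a general linear form in the $X_i$ map $B$ birationally into $\mathbb P^1\times\mathbb P^1$. So the genus of $B$ is at most the product of the two degrees.
\end{proof}

Given a non-constant $w\in\mathbb C(B)$ and an integer $m\geq1$, let $\Sigma_0$ and $\Sigma_\infty$ be the sets of zeros and poles of $w$. Put $e_p=m|\ord_pw|$ and $\fu=m\deg w$, so that $\sum_{\Sigma_0}e_p=\sum_{\Sigma_\infty}e_p=\fu$.

\begin{proposition}\label{transfer}
Let $\mathcal F$ be a finite set of polynomials in $\cR[X]$ of degree at most $E$. There are $B,w,m$ as above, a ring homomorphism $F\mapsto F^*$ from $\cR[X]$ to $\mathbb C(B)$, and numbers $\varepsilon_p\geq0$, such that the genus of $B$ and $\sum_p\varepsilon_p$ are at most $O(1)\fu$, and every $F\in\mathcal F$ satisfies the following.
\begin{itemize}
\item[(i)] $F^*=0$ if and only if $F(P)=0$.
\item[(ii)] $\ord_pF^*\geq\nu(F(P))e_p-\varepsilon_p$ for $p\in\Sigma_0$.
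\item[(iii)] If the coefficients of $F$ lie in $\cR_s$, then $\ord_pF^*\geq-se_p-\varepsilon_p$ for $p\in\Sigma_\infty$, and $\ord_pF^*\geq-\varepsilon_p$ for all other $p$.
\end{itemize}
The implied constant does not depend on $\mathcal F$.
\end{proposition}

\begin{proof}
We use Lemma~\ref{basis}, and regard the monomials $x$ and $x_i$ as elements of $\cR[X]$. Modulo the relations
\begin{equation}\label{relations}
\lambda x-\sum_i\lambda_{x,i}x_i=0,
\end{equation}
each $F\in\mathcal F$ satisfies $\lambda F=\sum_iG_{F,i}x_i$, where $\ord G_{F,i}\geq\nu(F(P))-\Delta$. In particular, all the $G_{F,i}$ vanish if $F(P)=0$.

Choose a homomorphism $\phi:\Gamma\to\frac1m\mathbb Z$, for a suitable $m$, such that $|\phi(\gamma)-\deg\gamma|\leq1$ for all the exponents of $\lambda$, the $\lambda_{x,i}$, the $G_{F,i}$ and the coefficients of the $F\in\mathcal F$. Choose an embedding $\iota:\cR\to\mathbb C$, and define $\cR\to\mathbb C[w^{\pm1}]$ by $az^\gamma\mapsto\iota(az^\gamma)w^{m\phi(\gamma)}$ for $a\in K$. Setting $w=1$ shows that this map is injective.

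The point $P$ solves~\eqref{relations}, together with the inequations $F\neq0$ for those $F\in\mathcal F$ with $F(P)\neq0$. By the Nullstellensatz, this system has a solution over $\overline{\mathbb C(w)}$. Lemma~\ref{point}, with $L=O(1)m$, gives a solution $X^*\in\mathbb C(B)^k$. This defines the homomorphism, and (i) holds.

Let $\pi_p$ be the largest order of a pole of the $X_i^*$ at $p$, and put $\varepsilon_p=(2\Delta+2)e_p+E\pi_p$. Then (iii) is immediate. For $p\in\Sigma_0$, we have
\[
\ord_p\lambda^*\leq(\Delta+1)e_p,\qquad\ord_pG_{F,i}^*\geq(\nu(F(P))-\Delta-1)e_p,
\]
and (ii) follows.
\end{proof}

\section{Transcendence measures}\label{sec:measures}

\subsection{Approximation at a single scale}
An overlap $a_r\cdots a_{t-1}$ of period $q$ defines the element
\[
\eta=\frac{\xi_{r+q}-\beta^{-q}\xi_r}{1-\beta^{-q}}\in K,
\]
which is the value of the word obtained by repeating the period forever.

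\begin{definition}\label{approximant}
Let $0<c\leq1$. We call $\eta\in K$ a \emph{$(c,N)$-approximant} in either of the following cases.
\begin{itemize}
\item[(a)] It is defined by an overlap of excess at least $cN$ in the prefix of length $N$.
\item[(b)] $K=\mathbb Q$, $\vv$ is the real place, $\beta\geq2$ is an integer, and $|\xi-\eta|\leq\beta^{-t}$ for some $t$ with $2\mathrm h(\eta)/\log\beta+2cN\leq t\leq N$.
\end{itemize}
\end{definition}

\begin{theorem}\label{single}
Assume that $\mathbf a$ has linear complexity, and let $0<c\leq1$. There is a constant $C_2$, depending only on $c$, $\beta$ and $\vv$, with the following property. Let $d\geq1$, let $N$ be large enough in terms of $d$ and the other data, and let $\eta$ be a $(c,N)$-approximant. If $\alpha$ has degree at most $d$ over $K$ and
\[
C_2d^2\,\mathrm h(\alpha)\leq N,\qquad|\xi-\alpha|_\vv\leq|\beta|_\vv^{-N},
\]
then $\alpha=\eta$.
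\end{theorem}

\begin{proof}
With $c_0$ as in Theorem~\ref{D}, put
\[
\delta=\frac{c}{14\vartheta(c_0+3)},\qquad C_2=\frac{7}{\delta\log|\beta|_\vv}.
\]
Suppose that for some $d$ there are counterexamples $(N_j,\eta_j,\alpha_j)$ with $N_j\to\infty$. We may assume that they all fall under the same case of Definition~\ref{approximant}. Let $M$ be a large integer and put $n_j=\lfloor N_j/M\rfloor$.

Apply Lemma~\ref{decomp} at the scale $n_j$ to $\xi_{N_j}$, and in case (a) also to $\xi_{r_j}$ and $\xi_{r_j+q_j}$. The number of terms is bounded in terms of $M$, so these decompositions have the same shape for almost all $j$. Their values $\pi_l$ give a point $P\in\cK^k$. Their positions $u_l$, together with $(q_j)$ in case (a), give the exponents. We are now in the setting of \S\ref{setting}.

The group $\Gamma$ depends on $M$, but $k$ and the $\hgt(P_i)$ are bounded independently of $M$. Hence so is every $O(1)$ below, and we may take $M$ large compared with all of them. Put $y=(\xi_{N_j})\in\cM_{1,M}$. We have
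\[
\nu(y)\geq0,\qquad\nu(y-\alpha)\geq M,\qquad\hgt(\alpha)\leq\frac{\delta M}{7d^2},\qquad\alpha\neq\eta .
\]
Below, $E=O(1)$ is enlarged whenever necessary.

\medskip
\emph{Step 1: the approximant.} We claim that $\eta=U/V$, where
\begin{equation}\label{UV}
U\in\cM_{E,s},\quad V\in\cM_{E,q},\quad\nu(Vy-U)\geq t,\quad s+q+cM\leq t\leq M
\end{equation}
for some real numbers $0\leq q\leq s$ and $t$.

In case (a), let $U$ and $V$ be the numerator and the denominator in the definition of $\eta$. Let $q,s,t$ be the limits of $q_j/n_j$, $(r_j+q_j)/n_j$ and $t_j/n_j$. The claim follows from
\[
V_j\xi-U_j=\sum_{i\geq t_j}(a_i-a_{i-q_j})\beta^{-i}.
\]

In case (b), we have $\vartheta=1$. With $H=\hgt(\eta)$, we also have $2H+2cM\leq M$ and $\nu(y-\eta)\geq2H+2cM$. Apply Lemma~\ref{equation} to $\eta$ with the parameters
\[
(d,e,\epsilon,D,T)=\bigl(1,\,1,\,c/6,\,\lceil H+cM/3\rceil,\,\lfloor2H+cM/2\rfloor\bigr).
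\]
It gives $\eta=U/V$ with $s=q=\lceil H+cM/3\rceil$. As $\nu(Vy-U)\geq2H+2cM-O(1)$, we can take $t=s+q+cM$.

\medskip
\emph{Step 2: an equation for $\alpha$.} Put $e=\lceil6\vartheta d\rceil\leq7\vartheta d$, $D=\lceil\delta M/d\rceil$ and $T=\lfloor eD/2\rfloor$. Then $e\hgt(\alpha)\leq\vartheta D$ and $T\geq3\vartheta dD-1$, while
\begin{equation}\label{sizes}
2\vartheta dD\leq\frac{cM}{21}+O(1),\qquad(c_0+3)eD\leq\frac{cM}{2}+O(1).
\end{equation}
By Lemma~\ref{equation} with $\epsilon=1$, the number $\alpha$ is a root of a polynomial $Q\neq0$ of degree at most $e$ with coefficients in $\cM_{E,D}$.

We have $Q(\eta)\neq0$. Indeed, otherwise~\eqref{liouville} and~\eqref{heights} would give $\nu(\alpha-\eta)\leq2\vartheta dD+O(1)$. But $\nu(V)\leq q+O(1)$ by Lemma~\ref{basis}(iii), so $\nu(\alpha-\eta)\geq cM-O(1)$ by~\eqref{UV}. This contradicts~\eqref{sizes}.

Let $e_0$ be the number of distinct roots of $Q$. The pairs $(A,A_1)$ with $AQ'=A_1Q$, $\deg A\leq e_0$ and $\deg A_1<e_0$ form a line. For a non-zero pair, $A$ is squarefree and has the same roots as $Q$. By Cramer's rule, we can take the coefficients of $A$ to be integer polynomials of degree at most $2e$ in those of $Q$. They then lie in $\cM_{E,2eD}$. Since $A(\alpha)=0$,
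\begin{equation}\label{Ay}
\nu(A(y))\geq M-O(1).
\end{equation}

\medskip
\emph{Step 3: specialization.} Represent $y$, $U$, $V$ and the coefficients of $Q$ by polynomials in $\cR[X]$, according to the sets $\cM_{E,\cdot}$ to which they belong. Let $\mathcal F$ consist of these polynomials and of the resulting expressions for
\begin{itemize}
\item the coefficients and the discriminant of $A$;
\item the coefficients of the pseudo-remainder of $Q$ by $A$;
\item $A(y)$, $Vy-U$ and $V^{e_0}A(U/V)$.
\end{itemize}
All have degree $O(1)$. Apply Proposition~\ref{transfer}, and put $\eta^*=U^*/V^*$. By (i), the polynomial $A^*$ is squarefree of degree $e_0$, it divides $Q^*\neq0$, and $A^*(\eta^*)\neq0$. By Gauss's lemma and (iii),
\[
\mathfrak h(A^*)\leq\mathfrak h(Q^*)\leq(D+O(1))\fu .
\]
Theorem~\ref{D}, applied to $A^*$ and $\Sigma=\Sigma_0\cup\Sigma_\infty$, now gives
\begin{equation}\label{upper}
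\sum_{p\in\Sigma_0\cup\Sigma_\infty}m_p(\eta^*)\leq2\deg\eta^*+(c_0eD+O(1))\fu .
\end{equation}

\medskip
\emph{Step 4: counting the contacts.} Let $o_p=\min\{\ord_pU^*,\ord_pV^*\}$ and $o=\sum_{p\in\Sigma_0}o_p$. By (iii),
\begin{equation}\label{degree}
\deg\eta^*=-\sum_po_p\leq(s+O(1))\fu-o .
\end{equation}
The number of poles of $\eta^*$ outside $\Sigma_\infty$ is $\sum_{p\notin\Sigma_\infty}(\ord_pV^*-o_p)$. By (iii) and the product formula, it is at most $(q+O(1))\fu$. Since $\infty$ is a target, we get
\begin{equation}\label{infinity}
\sum_{p\in\Sigma_\infty}m_p(\eta^*)\geq\deg\eta^*-(q+O(1))\fu .
\end{equation}

Let $\ell$ be the leading coefficient of $A^*$ and $\zeta_1,\ldots,\zeta_{e_0}$ its roots. Put
\[
\ell_p=\max\{0,\ord_p\ell\}+\sum_{i<i'}\delta_p(\zeta_i,\zeta_{i'}).
\]
By (iii) we have $\deg\ell\leq(2eD+O(1))\fu$. So~\eqref{disc} gives $\sum_p\ell_p\leq(3eD+O(1))\fu$. By Gauss's lemma,
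\[
\sum_i\delta_p(y^*,\zeta_i)\geq\ord_pA^*(y^*)-\ord_p\ell .
\]
If $\zeta_1$ is a root closest to $y^*$ at $p$, then $\delta_p(y^*,\zeta_i)\leq\delta_p(\zeta_1,\zeta_i)$ for $i\neq1$. For $p\in\Sigma_0$, we deduce from (ii), \eqref{Ay} and~\eqref{UV} that
\[
m_p(y^*)\geq Me_p-\varepsilon_p-\ell_p,\qquad\delta_p(y^*,\eta^*)\geq te_p-\varepsilon_p-o_p .
\]
The number $m_p(\eta^*)$ is at least the smaller of these two quantities. Since $t\leq M$, $\ell_p\geq0$ and $o_p\geq-\varepsilon_p$, it is at least $te_p-o_p-\ell_p-2\varepsilon_p$. Hence
\begin{equation}\label{zero}
\sum_{p\in\Sigma_0}m_p(\eta^*)\geq(t-3eD-O(1))\fu-o .
\end{equation}

Insert~\eqref{degree}, \eqref{infinity} and~\eqref{zero} in~\eqref{upper}. The terms $o$ cancel, and after division by $\fu$ we find
\[
cM\leq t-s-q\leq(c_0+3)eD+O(1).
\]
For large $M$, this contradicts~\eqref{sizes}.
\end{proof}

\subsection{Proofs of Theorems~\ref{A} and~\ref{B}}

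\begin{proof}[Proof of Theorem~\ref{A}]
For some $c$, there is a $(c,N)$-approximant for every large $N$. Let $\alpha\notin K$ have degree at most $d$, and put $N=\lceil C_2d^2\mathrm h(\alpha)\rceil$. By the Northcott property, $N$ is as large as we wish apart from finitely many $\alpha$. Approximants lie in $K$, so Theorem~\ref{single} gives $|\xi-\alpha|_\vv>|\beta|_\vv^{-N}$. The theorem follows with $C=2C_2\log|\beta|_\vv$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{A1}]
If $\xi$ is algebraic, Theorem~\ref{single} with $\alpha=\xi$ shows that $\xi\in K$. Suppose that $\xi$ is transcendental and not $K$-Liouville. An algebraic number $\alpha$ of degree $d$ satisfies $\mathrm H(\alpha)^d\leq(d+1)\mathrm H_{\mathrm{naive}}(\alpha)$. So Theorem~\ref{A}, applied in each degree, shows that Koksma's exponent satisfies $\omega_d^*(\xi)=O(d)$. The comparison between the exponents of Koksma and Mahler~\cite[Chapters~3 and~9]{Bu} gives $\omega_d(\xi)=O(d)$.
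\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\beta$ be the base. Given a large $N$, let $i$ be maximal such that $t=(2+\epsilon)\log q_i/\log\beta$ is at most $N$. The hypothesis gives $\log q_i\gg N$, and hence $t-2\mathrm h(p_i/q_i)/\log\beta\gg N$. So $p_i/q_i$ is a $(c,N)$-approximant for a fixed $c>0$. The two preceding proofs now apply without change.
\end{proof}

\section{Proof of Theorem~\ref{C}}\label{sec:LR}

We may assume that $\mathbf a$ is not eventually periodic. If $L$ is its constant of linear recurrence, then $p(n)\leq Ln$. For a letter $a$, let $f_a(x)=a+x/\beta$. For a word $W=b_1\cdots b_l$, let $f_W=f_{b_1}\circ\cdots\circ f_{b_l}$. Recall that the \emph{return words} to a factor are the words $a_r\cdots a_{r'-1}$, where $r<r'$ are consecutive occurrences of that factor.

\begin{lemma}\label{return}
Assume that $\mathbf a$ is linearly recurrent with dense overlaps, and that $\xi$ belongs to $K$ or is $K$-Liouville. Then there are a factor $F$ and an element $R\in K$ such that $f_W(R)=R$ for every return word $W$ to $F$.
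\end{lemma}

\begin{proof}
Let $N$ be large, and let $F$ be an overlap of excess at least $cN$ in the prefix of length $N$. Let $R$ be the value of the purely periodic word that extends $F$ with the given period. Put $N'=L(L+1)N$ and $c'=c/(L(L+1))$. Each occurrence $r$ of $F$ in the prefix of length $N'$ defines the $(c',N')$-approximant
\[
\eta_r=\xi_r+\beta^{-r}R .
\]
By the hypothesis on $\xi$, there are arbitrarily large $N$ for which some $\alpha\in K$ satisfies the conditions of Theorem~\ref{single} with the parameters $c'$, $N'$ and $d=1$. For such an $N$, all these $\eta_r$ equal $\alpha$.

Let $W$ be a return word to $F$. The word $WF$ has length at most $(L+1)N$, so it occurs in the prefix of length $N'$, say at $r$. The equality $\eta_r=\eta_{r+|W|}$ means that $f_W(R)=R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $\xi$ is not an $S$-number. By Corollary~\ref{A1}, Lemma~\ref{return} applies. It shows that $\xi_r+\beta^{-r}R$ has the same value for all the occurrences $r$ of $F$ in $\mathbf a$. Letting $r$ tend to infinity, we get $\xi\in K$. This proves the first assertion.

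Now let $\mathbf a$ be a linearly recurrent Arnoux--Rauzy word. It has dense overlaps by Proposition~\ref{epi}. The return words to any of its factors generate the free group on the alphabet~\cite{BDD}. If $\xi$ were not an $S$-number, Lemma~\ref{return} would therefore give $f_a(R)=R$ for every letter $a$. All the letters would then be equal to $R(1-1/\beta)$, which is absurd.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB07} B. Adamczewski and Y. Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. 165 (2007), 547--565.

\bibitem{AB11} B. Adamczewski and Y. Bugeaud, \emph{Nombres r\'eels de complexit\'e sous-lin\'eaire: mesures d'irrationalit\'e et de transcendance}, J. Reine Angew. Math. 658 (2011), 65--98.

\bibitem{AC} B. Adamczewski and J. Cassaigne, \emph{Diophantine properties of real numbers generated by finite automata}, Compos. Math. 142 (2006), 1351--1372.

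\bibitem{AF23} B. Adamczewski and C. Faverjon, \emph{A new proof of Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris 361 (2023), 1011--1028.

\bibitem{AF26} B. Adamczewski and C. Faverjon, \emph{A Liouville-type inequality for values of Mahler $M$-functions}, arXiv:2604.08208.

\bibitem{AhB} L. Ahlfors and L. Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960), 385--404.

\bibitem{Ba} A. Baker, \emph{On Mahler's classification of transcendental numbers}, Acta Math. 111 (1964), 97--120.

\bibitem{BH} I. Ben Yaacov and E. Hrushovski, \emph{Globally valued function fields: existential closure}, preprint, 2022.

\bibitem{BR} L. Bers and H. L. Royden, \emph{Holomorphic families of injections}, Acta Math. 157 (1986), 259--286.

\bibitem{BDD} V. Berth\'e, C. De Felice, F. Dolce, J. Leroy, D. Perrin, C. Reutenauer and G. Rindone, \emph{Acyclic, connected and tree sets}, Monatsh. Math. 176 (2015), 521--550.

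\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{Bu} Y. Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge University Press, 2004.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{Some new applications of the subspace theorem}, Compos. Math. 131 (2002), 319--340.

\bibitem{Du} F. Durand, \emph{Linearly recurrent subshifts have a finite number of non-periodic subshift factors}, Ergodic Theory Dynam. Systems 20 (2000), 1061--1078; corrigendum, 23 (2003), 663--669.

\bibitem{Ga} A. I. Galochkin, \emph{A transcendence measure for the values of functions satisfying certain functional equations}, Mat. Zametki 27 (1980), 175--183.

\bibitem{GJ} A. Glen and J. Justin, \emph{Episturmian words: a survey}, RAIRO Theor. Inform. Appl. 43 (2009), 403--442.

\bibitem{JV} J. Justin and L. Vuillon, \emph{Return words in Sturmian and episturmian words}, RAIRO Theor. Inform. Appl. 34 (2000), 343--356.

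\bibitem{Ng} Q.-K. Nguyen, \emph{Transcendence and measures via the refined Diophantine exponent}, arXiv:2605.30606.

\bibitem{Os} C. F. Osgood, \emph{Sometimes effective Thue--Siegel--Roth--Schmidt--Nevanlinna bounds, or better}, J. Number Theory 21 (1985), 347--389.

\bibitem{Sc} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. 190 (2012), 1--56.

\bibitem{Sl} Z. S{\l}odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. 111 (1991), 347--355.

\bibitem{St} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. 368 (1986), 134--141.

\bibitem{Ya04} K. Yamanoi, \emph{The second main theorem for small functions and related problems}, Acta Math. 192 (2004), 225--294.

\bibitem{Ya13} K. Yamanoi, \emph{Zeros of higher derivatives of meromorphic functions in the complex plane}, Proc. Lond. Math. Soc. 106 (2013), 703--780.

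\end{thebibliography}
\end{document}
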